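# The Jacquet–Langlands correspondence is motivated

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B_1,B_2$ be quaternion algebras over a totally real field, split at the same real places, and let $\pi$ be a Hilbert cusp form that transfers to both. We prove that the motives cut out by $\pi$ in the two Shimura varieties are isomorphic in André's category over $\overline{\mathbb Q}$. In particular, the Jacquet–Langlands correspondence is induced by an absolute Hodge class. This solves a problem posed by Ichino and Prasanna.

## 1. Introduction

Let $F$ be a totally real field with adèle ring $\mathbb A$, and let $\Sigma$ be a set of $d\ge1$ real places. Let $B_1,B_2$ be quaternion algebras over $F$ whose split real places are exactly those in $\Sigma$. Write $X_i$ for the tower of $d$-dimensional Shimura varieties of $B_i^\times$.

Fix integers $m_\sigma\ge0$, for $\sigma\mid\infty$, and an integer $w$, all of the same parity. Assume $w=0$ unless $\Sigma$ contains all real places. This ensures that the local system
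$$L_i=\bigotimes_{\sigma\mid\infty}\operatorname{Sym}^{m_\sigma}(\mathrm{std}_\sigma)\otimes\det(\mathrm{std}_\sigma)^{(w-m_\sigma)/2}$$
on $X_i$ comes from algebraic geometry.

Let $\pi$ be a cuspidal automorphic representation of $\mathrm{GL}_2(\mathbb A)$ that is cohomological for these coefficients. It corresponds to a Hilbert newform of weights $k_\sigma=m_\sigma+2$, with arbitrary nebentypus. Suppose that $\pi$ has Jacquet–Langlands transfers $\pi_i$ to $B_i^\times$. The space
$$M_i(\pi)=\operatorname{Hom}_{B_i^\times(\mathbb A_f)}\big(\pi_{i,f},H^d(X_i,L_i)\big)$$
has dimension $2^d$. It is the Betti realization of a motive with complex coefficients (see §2).

### Previous results

The $\ell$-adic realizations of $M_1(\pi)$ and $M_2(\pi)$ are isomorphic, by work of Langlands, Brylinski–Labesse, Carayol, Reimann and Nekovář (see [Ne]). The Tate conjecture therefore predicts an algebraic correspondence between them. When $d=1$ and all weights are $2$, it exists by Faltings's theorem.

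For higher cohomology, Ichino and Prasanna [IP2, §1] posed the problem of realizing the correspondence by an absolute Hodge class. An early version of their paper asks for either absolute Hodge classes "or better still, motivated cycles" in the sense of André [An].

The best previous result is [IP2, Theorem 1]. It assumes that $\pi$ has trivial central character and that the $B_i$ ramify at some real place. It gives a *Hodge class* inducing an isomorphism. Assuming Kottwitz's conjecture for unitary similitude groups, that class is also Galois invariant. It is not shown to be absolute Hodge.

Earlier, Oda and Murty–Ramakrishnan obtained related period relations (see [IP2]). Sweeting [Sw] constructed analogous Hodge classes for Yoshida lifts. Geometric forms of the correspondence exist in characteristic $p$ (see [HS]). The recent proof of the Hodge conjecture for CM abelian varieties [OA] does not apply, since $M_i(\pi)$ is in general not of CM type.

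### New results

**Theorem A.** $M_1(\pi)$ and $M_2(\pi)$ are isomorphic as André motives over $\overline{\mathbb Q}$ with complex coefficients.

There is no compactness assumption. Thus $X_1$ may be a Hilbert modular variety, and for $F=\mathbb Q$ the theorem covers newforms of every weight $k\ge2$.

Let $E\subset\mathbb C$ be a number field over which $L_1,L_2$ and the Hecke eigenvalues of $\pi$ are defined. At a level $K_i$, let $N_i$ be the $\pi$-isotypic part of $H^d(X_{i,K_i},L_i)$ with coefficients in $E$. Put $n_i=\dim\pi_{i,f}^{K_i}$.

**Corollary.** There is an isomorphism $N_1^{\oplus n_2}\cong N_2^{\oplus n_1}$ induced by motivated classes with coefficients in $E$. If $n_1=n_2$, there is such an isomorphism $N_1\cong N_2$. It has the following properties.

1. It is absolute Hodge. In particular, it respects the Hodge structures and the de Rham $\overline{\mathbb Q}$-structures, and it is Galois equivariant for all $\ell$ over a single number field.
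2. If the $\overline{\mathbb Q}_\ell$-realization of $M_1(\pi)$ is irreducible on every open subgroup, then in that realization it is Galois equivariant over the reflex field.
3. It is algebraic if the Lefschetz standard conjecture holds over $\mathbb C$.

We do not prove algebraicity unconditionally. Nor do we determine the field of definition outside case 2.

### Method

A related idea appears in the work of Okazaki and Yamauchi [OY]. They write a differential form on a Siegel threefold as a theta series. They identify it through an injective restriction to subvarieties with known cohomology, where it becomes a smaller theta series.

We apply a restriction argument to the Kudla–Millson theta forms of quaternionic skew-hermitian spaces, which were brought to this problem in [IP2]. The new step is the choice of subvariety. We enlarge the space until it contains an orthogonal sum of $d$ large subspaces, *each indefinite at only one real place*. On the corresponding product of Shimura varieties, a theta form becomes a sum of products of $d$ divisor classes. The restriction maps are jointly injective, by a version of Venkataramana's argument [Ve]. Hence all these theta classes are combinations of motivated classes (Theorem B in §5). In §6 we show that they induce an isomorphism.

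## 2. Motives with coefficients

We use the following results of André [An, Theorems 0.4 and 0.6.2, and §2.5].

- Motives over $\mathbb C$ defined by motivated correspondences form a semisimple Tannakian category. Let $\mathcal G$ be its group for Betti cohomology. For smooth projective $S$, the motivated classes are the $\mathcal G$-invariants in $H^{2j}(S,\mathbb Q(j))$.
- Algebraic classes, and Hodge classes on abelian varieties, are motivated.
- Motivated classes are absolute Hodge. On a variety defined over $\overline{\mathbb Q}$, they are defined over $\overline{\mathbb Q}$.

Let $S$ be smooth and quasi-projective, with normal crossings compactification $\bar S$. The lowest weight part $H^j_\flat(S)=W_jH^j(S)$ is the quotient of $H^j(\bar S)$ by the Gysin images of the boundary components [De1]. So $\mathcal G$ acts on it. Extending morphisms to compactifications shows that the action is independent of $\bar S$ and respects pullbacks, cup products and proper pushforwards.

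Take the category of polarizable $\mathbb Q$-variations of Hodge structure on $S$, tensor its morphisms with $\mathbb C$, and adjoin images of idempotents. Call an object *abelian* if it is a summand of a finite sum of variations $R^bf_*\mathbb Q(c)$, for abelian schemes $f:A\to S$. Abelian objects are stable under tensor products, duals and pullbacks.

**Lemma 2.1.** For abelian $L$, the group $\mathcal G_{\mathbb C}$ acts on the lowest weight part $H^a_\flat(S,L)$. The action is functorial in $L$. It respects pullbacks, cup products and finite étale traces.

*Proof.* Multiplication by integers on $A$ splits the Leray spectral sequence canonically and multiplicatively. It exhibits $H^a_\flat(S,R^bf_*\mathbb Q)$ as a $\mathcal G$-stable summand of $H^{a+b}_\flat(A)$. Only functoriality in $L$ remains to be checked.

By relative duality, a morphism $R^bf_*\mathbb Q(c)\to R^{b'}f'_*\mathbb Q(c')$ is a class
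$$u\in H^0\big(S,R^{2e}(f\times f')_*\mathbb Q(e)\big)\subset H^{2e}(A\times_SA',\mathbb Q(e))$$
for some $e$. We may assume $S$ connected. This summand injects into the cohomology of a fibre, so it has lowest weight. The image of $u$ is a Hodge class on an abelian variety. Hence $u$ is $\mathcal G$-invariant. It acts on cohomology by pullback, cup product with $u$, and proper pushforward, all of which are equivariant. ∎

If $L$ becomes abelian on a finite Galois étale cover, we define the action by taking invariants under the deck group.

For a Shimura datum of abelian type, the adjoint variation is abelian at small level. Indeed, it is a summand of $\operatorname{End}(R^1f_*\mathbb Q)$ for a Hodge type datum with the same adjoint datum [De2, 2.3.10].

It follows that $L_i$ is abelian on a finite cover of each component of $X_{i,K_i}$. If $w=0$, it is a summand of a tensor construction on the adjoint variation. If $\Sigma$ contains all real places, use the abelian scheme with first homology $B_i$. By Lemma 2.1, Hecke operators commute with $\mathcal G$.

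We recall the standard description of the cuspidal part [MS, Ha]. The $\pi_{i,f}$-isotypic cohomology is cut out by Hecke operators, lies in degree $d$, and is represented by cusp forms. The map $H_c^d\to H^d$ is bijective on it, so it lies in $H^d_\flat$. This gives the action of $\mathcal G_{\mathbb C}$ on $M_i(\pi)$. There is a decomposition into lines
$$M_i(\pi)=\bigoplus_{\varepsilon\in\{\pm\}^\Sigma}M_i(\pi)^\varepsilon ,$$
where $\varepsilon_\sigma$ records whether the form contains $dz_\sigma$ or $d\bar z_\sigma$.

Define $M_i(\pi^\vee)$ using $L_i^\vee$. Poincaré duality
$$M_i(\pi)\times M_i(\pi^\vee)\to\mathbb C(-d)$$
pairs type $\varepsilon$ with type $-\varepsilon$. It is $\mathcal G$-equivariant, since it can be computed on a compactification of the abelian scheme.

## 3. Skew-hermitian spaces

Let $B$ be a quaternion algebra over $F$ that is split at every real place. Fix isomorphisms $B_\sigma\cong M_2(\mathbb R)$.

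Let $V$ be a nondegenerate skew-hermitian free right $B$-module of rank $r$. On $U_\sigma=V_\sigma e_{11}$ the form takes values in $\mathbb Re_{21}$ and is symmetric. So $U_\sigma$ is a real quadratic space of dimension $2r$, whose form we call $Q$. We may fix the sign of $Q$ at each $\sigma$ as we please, provided we use the same convention for all $V$.

Say that $V$ has *type $T$* if $U_\sigma$ has signature $(2r-2,2)$ for $\sigma\in T$ and is positive definite otherwise. Say that $V$ is *positive* if $T=\emptyset$.

**Lemma 3.1.** There are positive spaces of every rank. If $V$ has type $\Sigma$ and rank $dr+1$, with $r\ge1$, there is an orthogonal decomposition
$$V=W\oplus\bigoplus_{\sigma\in\Sigma}V[\sigma],\tag{1}$$
where $V[\sigma]$ has type $\{\sigma\}$ and rank $r$, and $W$ is positive of rank one.

*Proof.* A space of rank one is given by an invertible element of $B$ of trace zero. At a real place, the trace zero elements correspond linearly and bijectively to binary quadratic forms. Weak approximation gives the first assertion.

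Suppose that $V$ has rank at least $2$ and type $T\ni\sigma$. Consider the $x\in V\otimes_{\mathbb Q}\mathbb R$ for which the binary form attached to $\langle x,x\rangle$ is negative definite at $\sigma$ and positive definite elsewhere. They form a nonempty open set, so some such $x$ lies in $V$. Then $x^\perp$ has type $T\setminus\{\sigma\}$.

Splitting off $d$ such lines leaves a positive space. Diagonalize it and distribute its lines among the summands. ∎

Let $V$ have rank at least $2$ and type $T\ne\emptyset$. Let $G_V$ be the identity component of its isometry group, viewed over $\mathbb Q$. Put $G_V(\mathbb Q)^+=G_V(\mathbb Q)\cap G_V(\mathbb R)^0$.

The symmetric domain is $D_V=\prod_{\sigma\in T}D(U_\sigma)$. Here $D(U_\sigma)$ is the space of negative planes, with the complex structure given by an orientation. Subspaces always receive the induced orientation.

Write $X_V$ for $\Gamma\backslash D_V$, where $\Gamma\subset G_V(\mathbb Q)^+$ is any sufficiently small neat arithmetic subgroup. For a representation $R$ of $G_V$, put
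$$H^j(V,R)=\varinjlim_\Gamma H^j(\Gamma\backslash D_V,R).$$
The transition maps are injective, and $G_V(\mathbb Q)^+$ acts on the limit.

The representation $V$ gives a variation of Hodge structure of weight zero, and this variation is abelian. To see this, add a positive space $W'$ of large rank. The datum for $V\oplus W'$ has type $D^{\mathbb R}$, so it is of abelian type [De2, 2.3.10]. Its adjoint variation, restricted to $X_V$, contains $\operatorname{Hom}_B(W',V)$, which is a sum of copies of $V$.

Let $\mathcal P_V$ be the tensor product, over all $\sigma\mid\infty$, of the spaces of complex $Q$-harmonic homogeneous polynomials of degree $m_\sigma$ on $U_\sigma$. It is an irreducible representation of $G_V$ with an invariant symmetric form $(\ ,\ )$. Its dual $L_V$ is an abelian local system.

For a nondegenerate subspace $W\subset V$, orthogonal projection gives an inclusion $\mathcal P_W\subset\mathcal P_V$. If $W$ is positive and $p\in\mathcal P_W$ is real and nonzero, then $(p,p)\ne0$.

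## 4. A restriction theorem

In this section $V$ has rank at least $2d+2$ and nonempty type $T\subset\Sigma$. Thus
$$n:=\dim U_\sigma-2\ge4d+2.$$
The boundary of the Baily–Borel compactification $X_V^*$ has dimension at most $|T|$. Its codimension is therefore greater than $4d$. We use two consequences.

**(L1)** For $j\le4d$, the group $H^j(X_V,R)$ is the space of square-integrable harmonic $R$-valued $j$-forms. Indeed, it equals $IH^j(X_V^*,R)$ in this range, and Zucker's conjecture applies [Lo, SS].

**(L2)** Let $Z$ be a general linear section of dimension $2d+1$ of $X_V^*$, in a Baily–Borel embedding. Then $Z$ is smooth, projective and contained in $X_V$. The map $H^j(X_V,R)\to H^j(Z,R)$ is bijective for $j\le2d$, by the Lefschetz theorem for quasi-projective varieties [GM, Part II].

In particular, $H^{2d}(X_V,L_V)=H^{2d}_\flat(X_V,L_V)$.

**Lemma 4.1.** If $|T|=1$, then $H^2(X_V,\mathbb C)$ is spanned by divisor classes.

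*Proof.* A unitary representation of $\mathrm{SO}(n,2)^0$ has no $(\mathfrak g,K)$-cohomology of type $(j,0)$ or $(0,j)$ for $0<j<n/2$ [VZ]. Since $n>4$, (L1) shows that every class in $H^2(X_V,\mathbb C)$ is represented by a closed $(1,1)$-form.

By (L2), the Hodge structure $H^2(X_V,\mathbb Q)$ is then pure of type $(1,1)$. By semisimplicity, its elements lift to Hodge classes on a smooth compactification. Apply the Lefschetz $(1,1)$ theorem. ∎

**Lemma 4.2.** Let $T=\Sigma$. There is a $G_V(\mathbb Q)^+$-invariant linear form $\deg$ on $H^{4d}(V,L_V\otimes L_V)$ such that $\deg(\alpha\cup\beta)$ is a nondegenerate pairing on $H^{2d}(V,L_V)$.

*Proof.* Put $N=dn$. Let $\eta$ be the class of the ample $\mathbb Q$-line bundle on $X_V^*$ that extends the canonical bundle. The boundary has real dimension at most $2d<2N-4d-1$. Hence $\eta^{N-2d}$ lifts uniquely to a class $z\in H_c^{2N-4d}(X_V)$.

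Contract $L_V\otimes L_V\to\mathbb C$ and put
$$\deg\gamma=\int_{X_V}\gamma\cup z\Big/\int_{X_V^*}\eta^N .$$
By uniqueness of $z$, this is compatible with change of level and with $G_V(\mathbb Q)^+$. It is a positive multiple of $\int_Z\gamma\cup\eta$. Nondegeneracy follows from (L2) and the hard Lefschetz theorem on $Z$ with coefficients in a polarizable variation. ∎

Now let $V$ have type $\Sigma$ and rank $dr+1$, with $r\ge2d+2$. A decomposition (1) gives a morphism of towers
$$\iota:Y=\prod_{\sigma\in\Sigma}X_{V[\sigma]}\longrightarrow X_V .$$
Fix a real nonzero $p\in\mathcal P_W$. It is fixed by $\prod G_{V[\sigma]}$, so evaluation at $p$ is a morphism of abelian objects $\iota^*L_V\to\mathbb C$. We obtain a $\mathcal G$-equivariant map
$$\rho:H^{2d}(V,L_V)\longrightarrow H^{2d}_\flat(Y,\mathbb C),$$
where the target is again a limit over levels.

**Proposition 4.3.** If $\rho(g\alpha)=0$ for all $g\in G_V(\mathbb Q)^+$, then $\alpha=0$.

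*Proof.* Put $\mathcal H=H^{4d}(V,L_V\otimes L_V)$. By (L1), the volume-normalized $L^2$ product is a $G_V(\mathbb Q)^+$-invariant inner product on $\mathcal H$. The vectors fixed by any arithmetic subgroup form a finite-dimensional space. Averaging over finite quotients of arithmetic groups therefore shows that $\mathcal H=S\oplus S^\perp$ for every stable subspace $S$.

Let $\gamma\mapsto\gamma_0$ be the orthogonal projection onto the invariants. Two facts follow.

- The vector $\gamma_0$ is a finite linear combination of translates of $\gamma$. For this, take $S$ to be their span.
- Every invariant linear form factors through $\gamma\mapsto\gamma_0$. For this, take $S$ to be its kernel.

By real approximation, an invariant harmonic form is invariant under $G_V(\mathbb R)^0$. Its class thus comes from $H^{4d}(\mathfrak g,K;L_V\otimes L_V)$. By Wigner's lemma [BW, I.4], only the trivial summand of $L_V\otimes L_V$ contributes. That summand is spanned by the invariant form $t=(\ ,\ )$ on $\mathcal P_V$.

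The ring $H^*(\mathfrak g,K;\mathbb C)$ is the cohomology of a product of $n$-dimensional quadrics. Since $4d<n$, every invariant in $\mathcal H$ has the form $c\otimes t$, where $c$ is a homogeneous polynomial of degree $2d$ in the Kähler classes $h_\sigma$, $\sigma\in\Sigma$.

Suppose that $\alpha\ne0$ satisfies the hypothesis. By Lemma 4.2 there is a $\beta$ such that $\gamma=\alpha\cup\beta$ has nonzero degree. Then $\gamma_0=c\otimes t$ with $c\neq0$.

Restrict to $Y$ and evaluate at $p\otimes p$. This sends each translate $g\gamma$ to $\rho(g\alpha)\cup\rho(g\beta)=0$. It therefore kills $\gamma_0$, so $(p,p)\,\iota^*c=0$.

But $\iota^*h_\sigma$ is the Kähler class of the factor $X_{V[\sigma]}$, and its powers up to the $2d$-th are nonzero by (L1). The Künneth formula gives $\iota^*c\ne0$. Since $(p,p)\ne0$, this is a contradiction. ∎

## 5. Theta classes are motivated

The form $\operatorname{tr}_{B/F}\langle\ ,\ \rangle$ makes $V$ a symplectic $F$-space. Fix a nontrivial character of $\mathbb A/F$. Let $\omega=\omega_\infty\otimes\omega_f$ be the Weil representation, and let $\Theta$ be its theta distribution.

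The subspaces $V_\sigma e_{11}$ and $V_\sigma e_{22}$ are complementary Lagrangians, both stable under the isometry group. So we may realize $\omega_\infty$ on the Schwartz space $\mathcal S(U)$, where $U=\bigoplus_\sigma U_\sigma$, with $G_V(\mathbb R)^0$ acting by linear substitution.

Let $\mathcal T_V$ be the space of tempered distributions $\varphi\mapsto\Theta(\varphi\otimes\varphi_f)$, for $\varphi_f\in\omega_f$. It has three properties.

- **(T1)** $\mathcal T_{V\oplus V'}=\mathcal T_V\otimes\mathcal T_{V'}$.
- **(T2)** $\mathcal T_V$ is stable under $G_V(\mathbb Q)^+$, and each element is fixed by an arithmetic subgroup.
- **(T3)** No nonzero Schwartz function is killed by all of $\mathcal T_V$.

Property (T1) is the factorization of the Weil representation over orthogonal sums.

Stability in (T2) follows from the invariance of $\Theta$ under the rational symplectic group. If $\gamma$ lies in a deep enough congruence subgroup, one of its two lifts to the real metaplectic group fixes a given $\theta\in\mathcal T_V$. Linear substitution by $\gamma$ is also one of these lifts. Hence $\gamma\theta=\pm\theta$, and a subgroup of index at most two fixes $\theta$.

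For (T3), use a rational Schrödinger model. There $\mathcal T_V$ contains the sum over any rational coset of any lattice. Passing to sparser lattices recovers the value of the function at every rational point.

For positive definite $U_\sigma$, put $\phi_{U_\sigma}=e^{-\pi Q}$. For signature $(n,2)$, let $\phi_{U_\sigma}$ be the Kudla–Millson form ([KM]; see also [Ku, §7]). It is a closed $(1,1)$-form on $D(U_\sigma)$ with values in $\mathcal S(U_\sigma)$, invariant under $\mathrm{SO}(U_\sigma)^0$.

At the point corresponding to a decomposition $U_\sigma=U_+\oplus U_-$, it is a nonzero constant times
$$\sum_{a,b=1}^n\Big(x_ax_b-\frac{\delta_{ab}}{4\pi}\Big)e^{-\pi(Q(x_+)-Q(x_-))}\,\xi_a\wedge\bar\xi_b.\tag{2}$$
Here the $x_a$ are orthonormal coordinates on $U_+$, and the $\xi_a$ are the corresponding coordinates on the holomorphic tangent space $U_+\otimes\mathbb C$. If $U_\sigma=U'\oplus U''$ with $U''$ positive definite, then
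$$\phi_{U_\sigma}|_{D(U')}=\phi_{U'}\otimes\phi_{U''}.\tag{3}$$

Put $\Phi_V=\bigwedge_\sigma\phi_{U_\sigma}$. For $\tau=(s_\sigma,t_\sigma)_{\sigma\mid\infty}$, with $s_\sigma>0$ and $t_\sigma\in\mathbb R$, define
$$\varphi^\tau(x)=e^{i\sum_\sigma t_\sigma Q(x_\sigma)}\varphi\big((s_\sigma x_\sigma)_\sigma\big).$$
These operators form a group. They commute with $G_V(\mathbb R)^0$ and respect orthogonal sums.

For $\theta\in\mathcal T_V$, define an $L_V$-valued form on $D_V$ by
$$\vartheta(\theta,\tau)(q)=\theta\big((q\,\Phi_V)^\tau\big),\qquad q\in\mathcal P_V$$
(compare [FM]). It is closed. By (T2), it defines a class in $H^{2|T|}(V,L_V)$, which we call a *theta class*. Translates of theta classes under $G_V(\mathbb Q)^+$ are theta classes.

**Theorem B.** Let $V$ have type $\Sigma$ and rank at least $2$. Every theta class lies in $H^{2d}_\flat(V,L_V)$, and is $\mathcal G$-invariant after the Tate twist $(d)$.

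*Proof.* First suppose that $V$ has rank $dr+1$ with $r\ge2d+2$. Then all of $H^{2d}(V,L_V)$ has lowest weight. Use the decomposition (1) and the map $\rho$ of §4.

By (T1), $\theta$ is a finite sum of tensors $\theta_W\otimes\bigotimes_{\sigma\in\Sigma}\theta_\sigma$. The polynomial $p$ depends only on the $W$-variables. So, for each such tensor, (3) gives
$$\rho\big(\vartheta(\theta,\tau)\big)=\theta_W\big((p\,\Phi_W)^\tau\big)\prod_{\sigma\in\Sigma}\Big[\theta_\sigma\big(\Phi_{V[\sigma]}^\tau\big)\Big].$$
The first factor is a number. The factor indexed by $\sigma$ lies in $H^2(X_{V[\sigma]},\mathbb C)$, which is spanned by divisors by Lemma 4.1. Thus $\rho$ sends every theta class to a linear combination of algebraic classes.

Let $\vartheta$ be a theta class, twisted by $(d)$, and let $a\in\mathcal G(\mathbb C)$. Each $g\in G_V(\mathbb Q)^+$ acts by isomorphisms of varieties and of variations, so it commutes with $a$. Since $g\vartheta$ is a theta class,
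$$\rho\big(g(a\vartheta-\vartheta)\big)=a\rho(g\vartheta)-\rho(g\vartheta)=0 .$$
Proposition 4.3 gives $a\vartheta=\vartheta$.

For general $V$, choose a nonzero positive space $W'$ such that $V'=V\oplus W'$ has a rank of the kind just treated. Given $\theta$ and $\tau$, use (T3) to choose $\theta'\in\mathcal T_{W'}$ with $\theta'(\Phi_{W'}^\tau)=1$.

Restrict $\vartheta(\theta\otimes\theta',\tau)$ to $X_V$, and apply the map $L_{V'}\to L_V$ dual to $\mathcal P_V\subset\mathcal P_{V'}$. By (3), the result is $\vartheta(\theta,\tau)$. Both operations preserve lowest weight parts and are $\mathcal G$-equivariant. ∎

## 6. Proof of Theorem A

### 6.1. The quaternionic Shimizu lift

We may assume $B_1\not\cong B_2$. Let $B$ have Brauer class $[B_1]+[B_2]$. It is split at all real places, and $\pi$ transfers to a representation $\pi_B$ of $B^\times(\mathbb A)$.

Ichino and Prasanna [IP1] construct a skew-hermitian $B$-space $V$ of rank two whose connected similitude group is $(B_1^\times\times B_2^\times)/F^\times$. Generalizing a theorem of Shimizu, they prove that for unitary $\pi$ the global theta lift of $\pi_B$ is $\pi_1\boxtimes\pi_2$. See [IP1, §4], Lemmas 4.2 and 4.3 and the statement following them, in the arXiv numbering.

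Let $G_0=B_1^1\times B_2^1$ be the product of the norm one groups. Twisting by characters does not change the restriction of the space $\pi_i$ to $B_i^1(\mathbb A)$. The contragredient and the complex conjugate of $\pi_i$ are such twists. So their theorem has the following consequence, which is all we need.

**(S)** If $f$ is the restriction to $G_0(\mathbb A)$ of a form in $\pi_1\boxtimes\pi_2^\vee$, then $\bar f$ is a finite sum of functions
$$h\longmapsto\int_{B^1(F)\backslash B^1(\mathbb A)}\Theta\big(\omega(g,h)\varphi\big)f'(g)\,dg,\qquad \varphi\in\omega,\ f'\in\pi_B .$$

### 6.2. Theta classes give morphisms of motives

The group $G_0$ is isogenous to the connected isometry group of $V$. Hence $U_\sigma$ has signature $(2,2)$ for $\sigma\in\Sigma$ and is definite otherwise. Choose the signs in §3 so that $V$ has type $\Sigma$.

Let $G_0'\subset B_1^\times\times B_2^\times$ be the group of pairs with equal reduced norms. Its quotient by the diagonal scalars is the connected isometry group. It acts on $U_\sigma\otimes\mathbb C$ by $\mathrm{std}_\sigma^\vee\boxtimes\mathrm{std}_\sigma$. Therefore
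$$L_V\cong L_1^\vee\boxtimes L_2\tag{4}$$
as representations of $G_0'$.

A pair of Shimura homomorphisms $(h_1,h_2)$ takes values in $G_0'$. At $\sigma\in\Sigma$, it acts trivially on one definite plane of $U_\sigma$ and rotates the orthogonal plane. Replacing $h_2(z)$ by $h_2(\bar z)$ at $\sigma$ exchanges the roles of the two planes.

We can thus choose components $D_i$ of $(\mathbb C\setminus\mathbb R)^\Sigma$ for which the fixed plane is always the positive one. Then $D_1\times D_2=D_V$, for suitable orientations. Every $G_0'$-equivariant map between complexified rational representations is a complex combination of rational ones, and these respect the Hodge structures. So (4) is an isomorphism of abelian objects.

Let $\theta\in\mathcal T_V$. The Weil representation is defined on $G_0(\mathbb A)$, and its splitting over the connected semisimple group $G_0(F\otimes\mathbb R)$ is unique. Hence $\theta$ is fixed by $\Gamma=G_0(F)\cap(K_1\times K_2)$ for small levels $K_i$. The variety $\Gamma\backslash D_V$ is a finite étale cover of a component of $X_{1,K_1}\times X_{2,K_2}$.

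Take the trace of $\vartheta(\theta,\tau)$, extend it by zero, and project to the $\pi_1^\vee\boxtimes\pi_2$-isotypic part. By Theorem B, the resulting class is $\mathcal G$-invariant after the twist $(d)$.

Pair this class with vectors $a\in\pi_{1,f}$ and $b\in\pi_{2,f}^\vee$, shrinking the levels if necessary. Poincaré duality gives a $\mathcal G$-equivariant pairing
$$M_1(\pi)\times M_2(\pi^\vee)\to\mathbb C(-d),\qquad (x,y)\longmapsto\int_{\Gamma\backslash D_V}\vartheta(\theta,\tau)\wedge\Omega_{a,x}\wedge\Omega_{b,y}.\tag{5}$$
Here $\Omega_{a,x}$ and $\Omega_{b,y}$ are the cuspidal harmonic forms representing $x(a)$ and $y(b)$. The integral computes the cohomological pairing because theta forms have moderate growth, while rapidly decreasing forms compute cohomology with compact supports [Bo, §5].

Equivalently, (5) is a morphism of motives $M_1(\pi)\to M_2(\pi)$. The theta form has type $(1,1)$ at each $\sigma\in\Sigma$. So (5) vanishes unless $x$ and $y$ have opposite types, and the morphism sends each line $M_1(\pi)^\varepsilon$ into $M_2(\pi)^\varepsilon$.

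### 6.3. Nonvanishing

**Proposition 6.1.** For every $\varepsilon$, one of these morphisms is nonzero on $M_1(\pi)^\varepsilon$.

*Proof.* Take nonzero $x$ and $y$ of types $\varepsilon$ and $-\varepsilon$. The finite adelic groups permute components transitively. So we can choose $a,b$ such that $\Omega=\Omega_{a,x}\wedge\Omega_{b,y}$ is nonzero on $D_V$. By (4), this form has values in $\mathcal P_V$.

Fix a base point of $D_V$. Let $K_\infty\subset G_0(F\otimes\mathbb R)$ be its stabilizer, and let $\varphi_0\in\mathcal S(U)$ be the associated Gaussian.

At $\sigma\in\Sigma$, choose complex coordinates $u,v$ on $U_+,U_-$ with $Q=|u|^2-|v|^2$. Under $\mathrm{SO}(2)\times\mathrm{SO}(2)$, they have weights $(1,-1)$ and $(1,1)$ respectively, up to sign. The polynomials of weights $\pm(k,-k)$ are therefore the two spaces
$$u^k\,\mathbb C[|u|^2,|v|^2]\qquad\text{and}\qquad\bar u^k\,\mathbb C[|u|^2,|v|^2].\tag{6}$$

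Let $\mathcal P^c$ be the tensor product of the factors of $\mathcal P_V$ at the places outside $\Sigma$. The form $\Omega$ corresponds to a nonzero automorphic function
$$f:G_0(F)\backslash G_0(\mathbb A)\to\mathcal P^c$$
whose coordinates come from $\pi_1\boxtimes\pi_2^\vee$. It is equivariant for the compact archimedean factors. At $\sigma\in\Sigma$ it has weight $\pm(k_\sigma,-k_\sigma)$.

At such a place, $\Omega$ contains $dz_1\wedge d\bar z_2$ or $d\bar z_1\wedge dz_2$, multiplied by an extreme weight polynomial of degree $m_\sigma$. The two factors of $D(U_\sigma)$ are tangent to the two isotropic lines in $U_+\otimes\mathbb C$. By (2), the complementary coefficient of $\phi_{U_\sigma}$ is thus a nonzero multiple of $u^2$ or $\bar u^2$ times the Gaussian.

The product of the two polynomials is nonzero and homogeneous of degree $k_\sigma$. Its weight is opposite to that of $f$, since the integrand in (5) is $K_\infty$-invariant. By (6), it is a multiple of $u^{k_\sigma}$ or of $\bar u^{k_\sigma}$. Let $\mu$ be the product of these monomials over $\Sigma$.

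For $\theta\in\mathcal T_V$ and $\varphi\in\mathcal S(U)$, put
$$J_\theta(\varphi)=\int_{\Gamma\backslash G_0(F\otimes\mathbb R)}\theta(h\varphi)f(h)\,dh\ \in\mathcal P^c .$$
This is continuous in $\varphi$, by the rapid decay of $f$. The preceding computation shows that the integral (5) is a nonzero constant times the trace of the endomorphism
$$q\longmapsto J_\theta\big((\mu q\varphi_0)^\tau\big)\tag{7}$$
of $\mathcal P^c$. The compact factors act irreducibly on $\mathcal P^c$, so (7) is a scalar.

Suppose that (5) vanishes for all $\theta$ and $\tau$. Then (7) is always zero. Differentiate along the group of operators $\varphi\mapsto\varphi^\tau$. We find that $J_\theta$ kills every function obtained from some $\mu q\varphi_0$ by repeatedly applying, at the various places, multiplication by $Q$ and the Euler operator.

At $\sigma\in\Sigma$, these two operators multiply the leading term of a polynomial times the Gaussian by
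$$|u|^2-|v|^2\qquad\text{and}\qquad-2\pi(|u|^2+|v|^2).$$
By induction on the degree, they generate the whole of the relevant space (6), times the Gaussian. At $\sigma\notin\Sigma$, multiplication by $Q$ generates the full $\mathrm{SO}(4)$-isotypic space of polynomials from the harmonic ones.

Thus $J_\theta$ kills the $K_\infty$-isotypic component of $\mathbb C[U]\varphi_0$ that contains $\mu\mathcal P^c\varphi_0$. It kills the other components by equivariance. Since $\mathbb C[U]\varphi_0$ is dense in $\mathcal S(U)$, we get $J_\theta=0$ for every $\theta$.

By strong approximation for $G_0$, this says that
$$\int_{G_0(F)\backslash G_0(\mathbb A)}\Theta\big(\omega(h)\varphi\big)f(h)\,dh=0\qquad\text{for all }\varphi\in\omega.$$
Apply (S) to a coordinate $f_j$ of $f$. Fubini's theorem, which applies because cusp forms decay rapidly, gives $\int|f_j|^2=0$. Hence $f=0$, a contradiction. ∎

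### 6.4. Conclusion

For each $\varepsilon$, choose a morphism as in Proposition 6.1. All of them are diagonal with respect to the decompositions into lines. A general linear combination therefore has all $2^d$ diagonal entries nonzero. It is a $\mathcal G_{\mathbb C}$-equivariant isomorphism $M_1(\pi)\to M_2(\pi)$. The motives are defined over $\overline{\mathbb Q}$, so the isomorphism is too. This proves Theorem A. ∎

*Proof of the Corollary.* We have $N_i\otimes_E\mathbb C\cong M_i(\pi)^{\oplus n_i}$. Representations of $\mathcal G_E$ that become isomorphic over $\mathbb C$ are isomorphic over $E$. This gives the isomorphism.

Statement 1 holds because motivated classes are absolute Hodge and are defined over a number field. Statement 3 follows from the definition of motivated classes.

For statement 2, use the known $\ell$-adic isomorphism [Ne] to write both sides as sums of copies of one Galois representation. By hypothesis and Schur's lemma, a map that commutes with an open subgroup is a matrix of scalars. It therefore commutes with the full Galois group of the reflex field. ∎

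## References

[An] Y. André, *Pour une théorie inconditionnelle des motifs*, Publ. Math. IHÉS 83 (1996).

[Bo] A. Borel, *Stable real cohomology of arithmetic groups II*, in Manifolds and Lie Groups, Birkhäuser, 1981.

[BW] A. Borel and N. Wallach, *Continuous cohomology, discrete subgroups, and representations of reductive groups*, 2nd ed., AMS, 2000.

[De1] P. Deligne, *Théorie de Hodge II, III*, Publ. Math. IHÉS 40 (1971) and 44 (1974).

[De2] P. Deligne, *Variétés de Shimura*, Proc. Sympos. Pure Math. 33, part 2 (1979).

[FM] J. Funke and J. Millson, *Cycles with local coefficients for orthogonal groups and vector-valued Siegel modular forms*, Amer. J. Math. 128 (2006).

[GM] M. Goresky and R. MacPherson, *Stratified Morse theory*, Springer, 1988.

[Ha] G. Harder, *Eisenstein cohomology of arithmetic groups. The case* $\mathrm{GL}_2$, Invent. Math. 89 (1987).

[HS] P. van Hoften and J. Sempliner, *A geometric Jacquet–Langlands correspondence for Shimura varieties*, arXiv:2609.08549.

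[IP1] A. Ichino and K. Prasanna, *Periods of quaternionic Shimura varieties. I*, Contemp. Math. 762 (2021); arXiv:1610.00166.

[IP2] A. Ichino and K. Prasanna, *Hodge classes and the Jacquet–Langlands correspondence*, Forum Math. Pi 11 (2023); arXiv:1806.10563.

[KM] S. Kudla and J. Millson, *The theta correspondence and harmonic forms I*, Math. Ann. 274 (1986).

[Ku] S. Kudla, *Algebraic cycles on Shimura varieties of orthogonal type*, Duke Math. J. 86 (1997).

[Lo] E. Looijenga, *$L^2$-cohomology of locally symmetric varieties*, Compositio Math. 67 (1988).

[MS] Y. Matsushima and G. Shimura, *On the cohomology groups attached to certain vector valued differential forms on the product of the upper half planes*, Ann. of Math. 78 (1963).

[Ne] J. Nekovář, *Eichler–Shimura relations and semisimplicity of étale cohomology of quaternionic Shimura varieties*, Ann. Sci. ÉNS 51 (2018).

[OA] OpenAI, *The rational Hodge conjecture for CM abelian varieties*, preprint, 2026, github.com/openai/math.

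[OY] T. Okazaki and T. Yamauchi, *On some Siegel threefold related to the tangent cone of the Fermat quartic surface*, arXiv preprint, 2013.

[SS] L. Saper and M. Stern, *$L_2$-cohomology of arithmetic varieties*, Ann. of Math. 132 (1990).

[Sw] N. Sweeting, *Tate classes and endoscopy for* $\mathrm{GSp}_4$ *over totally real fields*, arXiv:2211.10838.

[Ve] T. N. Venkataramana, *Cohomology of compact locally symmetric spaces*, Compositio Math. 125 (2001).

[VZ] D. Vogan and G. Zuckerman, *Unitary representations with non-zero cohomology*, Compositio Math. 53 (1984).
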